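\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\numberwithin{equation}{section}
\newcommand{\eps}{\epsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\W}{\mathbb W}
\newcommand{\G}{\mathcal G}
\newcommand{\Op}{{\rm Op}}
\newcommand{\Av}{{\rm Av}}
\newcommand{\rTF}{\rho^{\rm TF}}
\newcommand{\kk}{\mathsf k}
\newcommand{\cc}{\mathsf c}
\newcommand{\ff}{\mathsf f}
\newcommand{\tP}{\widetilde\Psi}
\newcommand{\negl}{{\rm negl.}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title{\bf Bose-Einstein Condensation of Dilute Gases\\ in Long, Thin Traps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A dilute Bose gas in a sufficiently long trap is not expected to condense, even in its ground state, because the fluctuations of its phase grow with the logarithm of the length. Lieb, Seiringer and Yngvason proved condensation in elongated traps when the length of the cloud is at most a fixed multiple of the healing length. They left open whether it extends into the one-dimensional Thomas-Fermi region, where the ratio of these lengths diverges. We show that it does. For the three-dimensional Hamiltonian with harmonic confinement and a bounded, repulsive pair potential of finite range, condensation is complete whenever $\sqrt{g/\rho_0}\,\ln N\to0$. Here $N$ is the particle number, $g$ the one-dimensional coupling constant and $\rho_0$ the one-dimensional density at the center. This is the whole range in which the theory of quasicondensates predicts complete condensation. In the rest of the Thomas-Fermi region we prove that the gas stays coherent over distances that are exponentially large in $\sqrt{\rho_0/g}$.

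The proof uses neither the Bethe ansatz nor the energy beyond its leading order. We construct a phase variable and show that phase slips are exponentially rare. Its fluctuations are then bounded at high energies by a double commutator, and at low energies by the positivity of the ground state.
\end{abstract}

\section{Introduction}

Cold atoms can be held in traps so narrow that their transverse motion is frozen \cite{G,KWW}. The motion along the trap is then that of the Lieb-Liniger gas \cite{LL}, and one may ask what becomes of Bose-Einstein condensation (BEC). An infinitely long gas is not expected to condense at zero temperature \cite{H,PS}, and for impenetrable particles this is a theorem of Lenard \cite{Le}. The mechanism is slow, however. The variance of the phase difference between two points should grow only logarithmically with their distance, with a coefficient that is small at weak coupling \cite{HM,PSW}. A weakly interacting cloud should therefore be a true condensate until its length is exponentially large.

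The rigorous theory of elongated traps is due to Lieb, Seiringer and Yngvason \cite{LSY}. They found the energy and density of the three-dimensional gas in five parameter regions. In the first two, where the cloud is not much longer than the healing length, they also proved BEC, by the method of \cite{LS}. In Region 3, the one-dimensional Thomas-Fermi (TF) region, the coupling is still weak but the cloud is much longer. They expected BEC in a part of this region and posed its proof as an open problem \cite[Sect.~5]{LSY}.

Later work has treated the one-dimensional limit at fixed particle number \cite{SY}, and condensation in one-dimensional models with very weak interaction \cite{S,SYZ}. In three dimensions, arguments that compare an error in the energy with the kinetic gap reach lengths that exceed the healing length by a power of the small parameter \cite{ABS,DG,F,J}. For exponentially large lengths they would require an exponentially accurate energy. Very recently, BEC in the three-dimensional thermodynamic limit was proved in \cite{O1,O2}, by averaging local changes of particle trajectories over long random routes that rarely meet. Such routes are not available in the two-dimensional space-time of a thin trap.

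In this paper we prove BEC in Region 3 up to the predicted threshold. With $\hbar=2m=1$ and $x=(x^\perp,z)\in\R^3$, the Hamiltonian is
\begin{equation}\label{ham}
H=\sum_{i=1}^N\big(h_i+V(z_i)\big)+\sum_{i<k}v_a(x_i-x_k),\qquad
h=-\Delta+\frac{|x^\perp|^2}{r^4}-\frac2{r^2},\quad V(z)=\frac{z^2}{L^4}.
\end{equation}
Here $v_a(x)=a^{-2}v(|x|/a)$, where $v\ge0$ is fixed, bounded, of finite range and of scattering length $1$. This is the model of \cite{LSY} with harmonic traps, less the energy of the transverse ground state $b_r(x^\perp)=\pi^{-1/2}r^{-1}e^{-|x^\perp|^2/2r^2}$. We write $\Psi>0$ for the normalized ground state and $\gamma$ for its one-particle density matrix, with ${\rm Tr}\,\gamma=N$.

The one-dimensional coupling constant is $g=8\pi a\int b_r^4=4a/r^2$, and the TF density is $\rTF=[\mu-V]_+/g$, with $\mu$ determined by $\int\rTF=N$. Its maximum is $\rho_0=\mu/g$ and its support is $[-R,R]$, with $R=L^2\sqrt\mu$. The healing length and the number of particles per healing length are
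\begin{equation}
\xi=\mu^{-1/2},\qquad M=\rho_0\xi=\sqrt{\rho_0/g}.
\end{equation}
Region 3 is the limit
\begin{equation}\label{reg}
M\to\infty,\qquad R/\xi\to\infty,\qquad r/\xi\to0 .
\end{equation}
These are the hypotheses of \cite[Thm.~2.3]{LSY}, since $R/\xi=(3NgL/4)^{2/3}$. Let
$$\phi(x)=\big(\rTF(z)/N\big)^{1/2}\,b_r(x^\perp).$$
Our main result is:

\begin{thm}[BEC in Region 3]\label{T1}
Suppose that (\ref{reg}) holds and that
\begin{equation}\label{cond}
\sqrt{g/\rho_0}\,\ln N\to0 .
\end{equation}
Then $N^{-1}\gamma-|\phi\ra\la\phi|\to0$ in trace norm.
\end{thm}

No relation between the rates in (\ref{reg}) is assumed. In particular, $r$ may be larger or smaller than the longitudinal particle spacing. Theorem~\ref{T1} is the case $\Lambda=2R$ of the following statement, which holds in all of Region 3, however large $N$ is.

\begin{thm}[Coherence length]\label{T2}
Suppose that (\ref{reg}) holds. Divide $[-R,R]$ into intervals $K$ of equal length $\Lambda\ge\xi$, and let $\phi_K=1_K\phi/\|1_K\phi\|$. If $M^{-1}\ln(\Lambda/\xi)\to0$, then
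\begin{equation}
\frac1N\sum_K\la\phi_K,\gamma\,\phi_K\ra\to1 .
\end{equation}
\end{thm}

Since the sequence of parameters is arbitrary, Theorem~\ref{T1} can also be read as a statement about a single system. For every $\eps>0$ there is a $c>0$ such that the condensate fraction exceeds $1-\eps$ whenever $M$, $R/\xi$ and $\xi/r$ exceed $1/c$ and $R\le\xi e^{cM}$.

The phase variance predicted in \cite{PSW} for two points at distance $d$ is a constant times $M^{-1}\ln(d/\xi)$. As $N=\frac43MR/\xi$, condition (\ref{cond}) says exactly that this is small across the cloud. We expect (\ref{cond}) to be necessary for complete condensation, but we do not prove this. Nor do we treat hard cores or anharmonic traps.

The idea of the proof is as follows. Put $\xi=1$, and suppose that the gas had a real-valued phase $\theta(z)$, with Fourier components $\theta_k$. A double commutator would bound the part of $\theta_k\Psi$ with excitation energy above $\omega$ by $1/(M\omega)$ in squared norm. The gradient of $\theta$ is local and, like a current, purely imaginary in the position representation. Because $\Psi$ is positive, this should bound the part below $\omega$ by $\omega/(Mk^2)$. The choice $\omega=|k|$ gives $1/(M|k|)$, whose integral is the logarithm.

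The phase exists only modulo $2\pi$, and only where the field does not vanish. We show that it can be continued along the trap except with probability $e^{-cM}$ per unit length, which suffices under (\ref{cond}). A second difficulty is that the two bounds call for different definitions of the phase. We therefore measure it in two ways, on alternating intervals.

Several of the tools have a history. The use of two spectral moments is standard in the theory of sum rules \cite{PS}, and the low energy bound is a negative norm estimate of the kind used in \cite{KV}. Its classical counterpart is the bound on phase gradients that follows from positivity of the dual model; see \cite{FS,EL}. Lemma~\ref{dom} is a path version of Ruelle's bounds \cite{Ru}. Lemma~\ref{har} is a Harnack inequality obtained by changing paths, in the spirit of \cite{ATW}; replacing pieces of trajectories among frozen ones is also the local step in \cite{O1}. Exponential bounds on the number of excited particles in the Gross-Pitaevskii regime appear in \cite{NR}.

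Section 2 contains the local estimates. In Section 3 we construct the phase, and in Section 4 we prove the two bounds on its fluctuations. The theorems are proved in Section 5, and some auxiliary lemmas in the Appendix.

\section{Local bounds}

From now on the unit of length is $\xi$. Then
\begin{equation}
g=\frac1M,\quad a=\frac{r^2}{4M},\quad V(z)=\frac{z^2}{R^2},\quad \rTF=M[1-V]_+,\quad N=\frac43MR,
\end{equation}
and $M\to\infty$, $R\to\infty$, $r\to0$. Note that $\|v_a\|_1=Ca$. We fix a small $\delta>0$ and call $\{V\le1-3\delta\}$ the {\it bulk}.

Constants $C,c>0$ depend only on $v$ and $\delta$. Constants $C_*,c_*>0$ may also depend on the length of a fixed small interval, and on the parameters $\eps,\ell,\nu$ of Section 3. This distinction will be important. All estimates are claimed sufficiently far along the sequence (\ref{reg}), uniformly in the position in the trap.

An interval $I$ also stands for the slab $\R^2\times I$. We write $N_I$ for the number of particles in it and $I^+$ for its neighborhood of radius $1$. The form $H_I\ge0$ is the part of $H$ that belongs to $I$: the form of $h$ integrated over the slab, plus the interaction of the pairs inside it, without $V$. The symbols $\Prob$, $\E$ and $\la\,\cdot\,\ra$ refer to $\Psi$, and $\la\,\cdot\,\ra_\Phi$ to the normalization of a vector $\Phi$. Finally, $E_k$ is the ground state energy of (\ref{ham}) with $k$ particles and the same $r,L,a$. It is also the lowest energy without Bose symmetry.

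\subsection{Energies and particle numbers}

We use two results of \cite{LSY}. By Theorem 2.3 of that paper, along every sequence in Region 3,
\begin{equation}\label{tf}
E_N=N-\frac M2\int[1-V]_+^2\,dz+o(N),
\end{equation}
and the longitudinal density, rescaled to length and mass of order one, converges weakly in $L^1$ to the rescaled TF density. By Theorem 3.2 of that paper, the lowest value $E^{\rm N}(k,d)$ of $H_I$ for $k$ particles in a slab of length $d$ satisfies
\begin{equation}\label{neu}
E^{\rm N}(k,d)\ge\frac{gk^2}{2d}\bigg(1-C\bigg[k^{-\frac1{14}}+\Big(\frac{kda}{r^2}\Big)^{\frac18}+\Big(\Big[1+\frac r{\sqrt k\,d}\Big]\Big(\frac{\sqrt k\,a}r\Big)^{\frac14}\Big)^{\frac4{39}}+\frac{ka}d\bigg]\bigg).
\end{equation}
The next two lemmas are derived from these in the Appendix.

\begin{lem}[Energy bounds]\label{en}
{\rm (i)} $0\le E_{k+1}-E_k\le C$ for $k\le2N$, and $E_{k+1}-E_k\ge1-\delta$ for $N\le k\le N+M$.

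{\rm (ii)} $H_I\le H-E_N+CN_{I^+}$ for every interval $I$.

{\rm (iii)} Let $\lambda_0$ be fixed and let $|I|$ lie in a fixed compact subset of $(0,\infty)$. Then $H_I\ge\lambda N_I-\frac12\lambda^2M|I|-o(M)$, uniformly for $\lambda\le\lambda_0$.

{\rm (iv)} If $[-R,R]$ is divided into equal intervals $I$ of such a length, then $\sum_I\E|N_I-\int_I\rTF|=o(N)$.
\end{lem}

\begin{lem}[Particle numbers]\label{num}
$\E\,e^{N_I}\le e^{CM}$ for every interval of length $1$. Moreover, there are $A\ge1$ and $c_1>0$, depending only on $v$ and $\delta$, such that $B=[z_0-A,z_0+A]$ satisfies $\Prob(N_B<c_1M)\le e^{-c_1M}$ for every $z_0$ in the bulk.
\end{lem}

In particular, $\la H_I\ra\le CM$ for intervals of bounded length.

\subsection{Moving particles}

The kernel $p_t$ of $e^{-th}$ is the product of the one-dimensional heat kernel and
\begin{equation}\label{meh}
\frac1{\pi r^2(1-q^2)}\exp\Big(-\frac{(1+q^2)(|x^\perp|^2+|y^\perp|^2)-4q\,x^\perp\!\cdot y^\perp}{2r^2(1-q^2)}\Big),\qquad q=e^{-2t/r^2}.
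\end{equation}
Hence
\begin{equation}\label{pt}
\int p_t(x,y)\,dy\le2,\qquad \int p_1(x,y)\,dy\le2e^{-|x^\perp|^2/4r^2},\qquad p_t\le C\kk(t),
\end{equation}
where $\kk(t)=t^{-3/2}+r^{-2}t^{-1/2}$.

Let $\W$ be the measure on paths $\omega:[-1,3]\to\R^3$ with transition kernels $p_t$ and Lebesgue measure for the initial point. Let $\W_x$ be its analogue for paths on $[0,3]$ that start at $x$. We extend $\Prob$ to $N$ paths by the Feynman-Kac formula,
$$
d\Prob=e^{4E_N}\Psi(\omega(-1))\Psi(\omega(3))\exp\Big(-\int_{-1}^3\Big[\sum_iV(\omega_i)+\sum_{i<k}v_a(\omega_i-\omega_k)\Big]dt\Big)\,d\W^N .
$$
The positions at each time have the density $\Psi^2$. Below, $S$ runs over ordered $m$-tuples of distinct particle labels, and $\int G(\omega)$ means $\int_0^3G_t(\omega(t))\,dt$.

\begin{lem}[Comparison with free paths]\label{dom}
For every function $f\ge0$ of $m$ paths,
\begin{equation}\label{dom1}
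\E\sum_Sf(\omega_S)\le\big(C(M+m)/r^2\big)^m\int f\,d\W^m .
\end{equation}
Let $G_t(x)\ge0$, which may depend on $\omega_S$, satisfy $\int(e^{\int G}-1)\,d\W\le C_1r^2m/M$. If $m\le cM$, then (\ref{dom1}) remains true with the additional factor $\exp(\sum_{k\notin S}\int G(\omega_k))$ on the left. In this case $c$ and $C$ depend also on $C_1$.
\end{lem}

The proof is in the Appendix. We now compare the values of $\Psi$ before and after several particles are moved. Their new positions must not be clustered, since $\Psi$ is very small on clusters.

Let $D=[0,r]^2$. Given an interval $I$ of fixed length and a fixed $\nu\ge1$, divide $D\times I$ into $n=k_1k_2^2$ congruent boxes, called {\it cells}. We cut $I$ into $k_1=\lceil M|I|/(\nu k_2^2)\rceil$ parts and each side of $D$ into $k_2=\lceil(Mr/\nu)^{1/3}\rceil$ parts. Then $n=(1+o(1))M|I|/\nu$, and a cell $\alpha$ has volume
$$|\alpha|=r^2|I|/n=(1+o(1))\,\nu r^2/M.$$
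If $Mr>\nu$, the sides of a cell are comparable. Otherwise its cross section is $D$ and its length is at least $r/2$.

A family of points in $D\times\R$ is called {\it sparse} if every cube of side $s>0$ contains at most $C_0(1+Ms\min\{s,r\}^2/r^2)$ of them. By the shape of the cells, we can choose an absolute constant $C_0$ such that the following family is always sparse: at most one point from each cell of two such partitions, and one arbitrary further point.

\begin{lem}[Harnack inequality]\label{har}
Let $B$ be as in Lemma~\ref{num} and $m\le cM$. For $x_S\in B^m$ let $y(x_S)$ be a measurable choice of a sparse family of $m$ points in $D\times B$. Let $X^S$ be the configuration $X$ with $x_S$ replaced by $y(x_S)$. Then, for $0\le p\le4$ and $f\ge0$ supported in $B^m$,
\begin{equation}\label{hareq}
\sum_S\int\Psi(X)^2f(x_S)\Big(\frac{\Psi(X)}{\Psi(X^S)}\Big)^pdX\le\Big(\frac{CM}{r^2}\Big)^m\int f\prod_{l=1}^me^{-|x_l^\perp|^2/4r^2}dx_l .
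\end{equation}
\end{lem}

\begin{proof}
{\it Step 1: Changing the paths.} Fix $X$, $S=(1,\dots,m)$ and times $\tau_l\in[2,3]$. In the Feynman-Kac formula for $\Psi=e^{-3(H-E_N)}\Psi$, integrate first over the pieces $\omega_l|_{[0,\tau_l]}$, $l\in S$, keeping their endpoints $e_l$ and everything else fixed. This gives a factor $Z(X)$, the integral of $e^{-\mathcal V}$ over unnormalized bridges, where $\mathcal V\ge0$ collects the potential terms that involve these pieces. The remaining integration does not depend on $x_S$. Thus, with $\E_X$ the expectation given $\omega(0)=X$,
\begin{equation}\label{ratio}
\ln\frac{\Psi(X)}{\Psi(X^S)}=-\ln\E_X\frac{Z(X^S)}{Z(X)}\le\E_X\ln\frac{Z(X)}{Z(X^S)} .
\end{equation}
Clearly $Z(X)\le\prod_lp_{\tau_l}(x_l,e_l)$.

For a lower bound on $Z(X^S)$ we use independent trial paths $\tilde\omega_l$, with expectation $\tilde\E$. Let $\eta>0$ be a small constant, chosen below. On $[0,\eta]$ the path $\tilde\omega_l$ starts at $y_l$ and has the kernels $p_t$, normalized by the mass $\mathfrak z_l=\int p_\eta(y_l,\cdot)\ge c$. On $[\eta,\tau_l]$ it is the $p$-bridge to $e_l$. By Jensen's inequality,
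$$
\ln Z(X^S)\ge\sum_l\tilde\E\ln\big[\mathfrak z_l\,p_{\tau_l-\eta}(\tilde\omega_l(\eta),e_l)\big]-\tilde\E\,\mathcal V .
$$
Put $\|x\|^2=(z-z_0)^2+|x^\perp|^2/r^2$. In the ratio of the two kernels the terms quadratic in $e_l$ cancel, up to a relative error of order $\eta+o(1)$. So (\ref{meh}) and $R\to\infty$ give
$$
\tilde\E\ln\frac{p_{\tau_l}(x_l,e_l)}{\mathfrak z_l\,p_{\tau_l-\eta}(\tilde\omega_l(\eta),e_l)}+\tilde\E\int V(\tilde\omega_l)\,dt\le C_\eta+\eta\|e_l\|^2 .
$$
We now average (\ref{ratio}) over independent, uniformly distributed $\tau_l$. The interaction with the other paths is then expressed by the potentials
$$
G^0_t(x)=1_{t\le\eta}\sum_l\tilde\E\,v_a(\tilde\omega_l(t)-x),\qquad
G^l_t(x)=1_{t>\eta}\int_2^3d\tau_l\,1_{t<\tau_l}\,\tilde\E\,v_a(\tilde\omega_l(t)-x).
$$

{\it Step 2: The potentials.} For $t\le\eta$ the density of $\tilde\omega_l(t)$ is at most $Cp_t(y_l,\cdot)$. Put $s=(t+a^2)^{1/2}$. The convolution of this density with $v_a$ is at most $Cas^{-3}e^{-c|x-y_l|^2/s^2}$ for $t\le r^2$. For $t\ge r^2$ it is at most $Car^{-2}s^{-1}$ times the corresponding Gaussian in $z$ alone. Summing over the sparse family gives $\|G^0_t\|_\infty\le Ca\,(\kk(s^2)+M/r^2)$. Therefore
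\begin{equation}\label{G0}
\int\|G^0_t\|_\infty\,dt\le C,\qquad \|G^0_t\|_1\le Cam .
\end{equation}

For $\eta<t<\tau_l$ the point $\tilde\omega_l(t)$ is Gaussian. Its variance is at least $c(\tau_l-t)$ along the trap and at least $c\min\{\tau_l-t,r^2\}$ across it. Its density is thus at most $C\kk(\tau_l-t)$. Since
\begin{equation}\label{kk}
a\int_0^3\!\!\int_0^3\min\{\kk(s),\kk(s')\}\,ds\,ds'\le Ca/r^2\le C/M,
\end{equation}
we obtain
$$
\|G^l_t\|_1\le Ca,\qquad \sup_{t',x}\int_{t'}^3dt\int p_{t-t'}(x,y)\,G^l_t(y)\,dy\le C/M .
$$
Expanding the exponential in time-ordered integrals, we conclude that for $\lambda\le cM$
\begin{equation}\label{Gl}
\int\big(e^{\lambda\int G^l}-1\big)\,d\W\le C\lambda a,\qquad \sup_x\int e^{\lambda\int G^l}d\W_x\le C .
\end{equation}
The interaction among the trial paths is at most $Cm$ before time $\eta$, by (\ref{G0}). Afterwards its average over the $\tau_l$ is at most $Cm^2/M$, by (\ref{kk}).

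{\it Step 3: Integration.} We have shown that the left side of (\ref{ratio}) is bounded by $\E_X$ of
$$
Cm+\eta\sum_{l\in S}\int_2^3\|\omega_l(t)\|^2dt+\sum_{k\notin S}\int G^0(\omega_k)+\sum_{l\in S}\sum_{k\ne l}\int G^l(\omega_k).
$$
By convexity, $(\Psi(X)/\Psi(X^S))^p$ is at most $C^m$ times $\E_X$ of
$$
\exp\Big(12\eta\sum_{l\in S}\int_2^3\|\omega_l\|^2\Big)+\exp\Big(12\sum_{k\notin S}\int G^0(\omega_k)\Big)+\frac1m\sum_{l\in S}\exp\Big(12m\sum_{k\ne l}\int G^l(\omega_k)\Big).
$$
We apply Lemma~\ref{dom} to each of the three terms. The parts of the paths before time $0$ produce the Gaussians in (\ref{hareq}), by (\ref{pt}).

For the first term, note that $p_t(x,e)\le Cr^{-2}e^{-c\|e\|^2}$ for $x\in B$ and $2\le t\le3$, with an absolute $c$. Each path thus contributes a factor $C$ if $\eta$ is small. For the second term, (\ref{G0}) gives $e^{12\int G^0}-1\le C\int G^0$, whose $\W$-integral is at most $Cam=Cr^2m/4M$. For the third, the first bound in (\ref{Gl}) treats the labels $k\notin S$. The potential $G^l$ depends only on $x_S$ and $\omega_l$, so the second bound then gives a factor $C$ for each $k\in S\setminus\{l\}$.
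\end{proof}

\subsection{Condensation in short intervals}

For an interval $I$ let $u_I=|I|^{-1/2}1_Ib_r$ and $q_I=1_I-|u_I\ra\la u_I|$. The operator $n^+_I=d\Gamma(q_I)$ counts the particles in $I$ that are not in the state $u_I$. It commutes with $N_I$.

\begin{prop}\label{loc}
There are $\sigma,C>0$, depending only on $v$ and $\delta$, with the following property. If $I$ is an interval in the bulk of fixed length $|I|\le1$, then
\begin{equation}\label{loceq}
\sigma M|I|\le N_I\le M|I|/\sigma\qquad\text{and}\qquad n_I^+\le CM|I|^2
\end{equation}
hold in the state $\Psi$ with probability at least $1-e^{-c_*M}$.
\end{prop}

\begin{proof}
By (\ref{dom1}), the factorial moment of $N_I$ of order $m=\lceil M|I|\rceil$ is at most $(CM|I|)^m$. This gives the upper bound on $N_I$.

For the lower bound, center $B$ in $I$ and let $\mathcal A=\{N_B\ge c_1M,\ N_I<\sigma M|I|\}$. Take the cells of $I$ with $\nu=1$. Let $m=\lfloor c_*M\rfloor$ be so small that Lemma~\ref{har} applies and $m\le\min\{\sigma M|I|,n/2,c_1M/2\}$. Choose $m$ distinct cells at random, and a uniformly distributed point $y_l$ in each. The joint density of these points is at most $(2/r^2|I|)^m$. With $f=\prod_l1_B(x_l)e^{|x_l^\perp|^2/8r^2}$, Schwarz' inequality gives
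$$
\Big(\frac{c_1M}2\Big)^{2m}\Prob(\mathcal A)^2\le\Big(\Av_y\sum_S\int f\,\frac{\Psi(X)^4}{\Psi(X^S)^2}\Big)\Big(\Av_y\sum_S\int_{\mathcal A,\ x_S\in B^m}\frac{\Psi(X^S)^2}f\Big).
$$
The first factor is at most $(CM)^m$, by Lemma~\ref{har}. In the second, the integration over $x_S$ gives $(Cr^2)^m$, and $X^S$ has at most $2\sigma M|I|$ particles in $I$. This factor is therefore at most $(C\sigma M)^m$. Thus $\Prob(\mathcal A)\le(C\sqrt\sigma)^m\le e^{-m}$ for small $\sigma$, and Lemma~\ref{num} completes the bound.

We turn to $n_I^+$. Let $\tilde I$ be the concentric interval of length $3|I|$, and let $\chi(z)$ be smooth with $1_I\le\chi\le1_{\tilde I}$. Put $Q=\chi-|\chi b_r\ra\la\chi b_r|/\int\chi$. The quadratic form of $Q$ is $\min_\lambda\int\chi|\varphi-\lambda b_r|^2$. Hence $q_I\le Q\le q_{\tilde I}$, and $d\Gamma(Q)\le C|I|^2H_{\tilde I}$ by the Neumann gap.

Let $\mathsf B=1+tQ$ with $t$ small, and $\Phi=\mathsf B^{\otimes N}\Psi$. The operator $\mathsf B^{\otimes N}$ commutes with $N_{\tilde I^{++}}$ and lies between $1$ and $\exp(tN_{\tilde I^{++}})$. Lemma~\ref{num} and H\"older's inequality therefore give $\la\exp(cN_{\tilde I^{++}})\ra_\Phi\le e^{CM}$, whence $\la N_{\tilde I^{++}}^2\ra_\Phi\le CM^2$.

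The inverse of $\mathsf B$ is $1-t\tilde Q$. Like $Q$, the operator $\tilde Q$ is the sum of a smooth function of $z$ and a rank one operator, whose vector is $b_r$ times a smooth function of $z$. All these functions are supported in $\tilde I$ and have $C^1$ norm at most $C_*$. Now
$$\big\la\mathsf B^{\otimes N}\Phi,(H-E_N)(\mathsf B^{-1})^{\otimes N}\Phi\big\ra=0 .$$
We expand the conjugation in each one-body and two-body term and use Schwarz' inequality. The one-body forms change by at most $C_*t$ times the form of $h+1$ on $\tilde I$. In the two-body terms the rank one operators are bounded by means of $\|v_a\|_1\|b_r\|_\infty^2\le C/M$. The result is
$$
\la H-E_N\ra_\Phi\le C_*t\,\big\la H_{\tilde I^+}+N_{\tilde I^+}+N_{\tilde I^+}^2/M\big\ra_\Phi .
$$
Choose $t=c_*$ small. Lemma~\ref{en}(ii) then yields $\la H_{\tilde I^+}\ra_\Phi\le CM$, with a constant that does not depend on $|I|$. Since $\mathsf B^2\ge1+2tq_I$, Jensen's inequality gives
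$$
\big\la(1+2t)^{n_I^+}\big\ra\le\|\Phi\|^2\le\exp\big(2t\la d\Gamma(Q)\ra_\Phi\big)\le\exp(CtM|I|^2).
$$
Markov's inequality finishes the proof.
\end{proof}

\section{The phase}

\subsection{Two measurements}

Fix a small $\eps>0$. We then fix a small length $\ell\le\eps^2$ and a large $\nu$, as required in Proposition~\ref{slip}. By allowing $\ell$ to vary within a factor $2$ along the sequence, we may assume that $\Lambda/2\ell$ is an integer. Divide $[-R,R]$ into intervals $\hat I_j$ of length $2\ell$, with left half $I_j$ and right half $I_j'$. Put $W_j=\hat I_j\cup\hat I_{j+1}$. We work in Fock space, with annihilation operators $\psi(u)$ and $\psi_x$. It is the tensor product of the Fock spaces of disjoint regions.

{\it The smooth measurement.} Fix $u\in C_c^\infty(0,1)$ with $u\ge0$ and $\int u^2=1$, and let $\kappa=\int u$. Let $u_j$ be $b_r$ times the normalized, rescaled copy of $u$ in $I_j$. Introduce auxiliary bosonic modes $\cc_j$ with vacuum $\Omega$, and put
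$$\beta_j=\psi(u_j)+\cc_j^*,\qquad\tP=\Psi\otimes\Omega .$$
The $\beta_j$ are commuting normal operators. In the state $\tP$ they are complex random variables, whose law is the Husimi distribution of the modes $u_j$.

{\it The rough measurement.} Divide each $D\times I_j'$ into $n$ cells as in Section 2.2, with the parameter $\nu$. For a cell $\alpha$ let $u_\alpha=1_\alpha b_r/\|1_\alpha b_r\|$, let $N_\alpha$ be its particle number, and define the contraction
\begin{equation}\label{U}
U_\alpha=\psi(u_\alpha)\,\ff(N_\alpha),\qquad \ff(k)=k^{-1/2}\,1(\sigma\nu/100\le k\le\nu/\sigma).
\end{equation}
Then $(1+{\rm Re}\,e^{-i\vartheta}U_\alpha)\,d\vartheta/2\pi$ is a positive operator valued measure on the circle, of total mass $1$. We call its outcome $\vartheta_\alpha$ and put
$$\zeta_j=\frac2n\sum_{\alpha\subset I_j'}e^{i\vartheta_\alpha}.$$

These measurements act on different tensor factors, so they have a joint operator valued measure. For a function $F$ of the outcomes, let $\Op(F)$ be its integral against this measure, and let $\E F=\la\Psi,\Op(F)\Psi\ra$. Then $\|\Op(F)\Psi\|^2\le\E|F|^2$, and
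\begin{equation}\label{op}
\Op(2e^{i\vartheta_\alpha})=U_\alpha,\qquad \Op(e^{ik\vartheta_\alpha})=0\quad\text{for }|k|\ge2 .
\end{equation}
For a function of the $\beta_j$ alone, $\Op(F)=\la\Omega|F|\Omega\ra$. We call $F$ {\it gauge invariant} if it is unchanged by a common rotation of all $\beta_j$ and $e^{i\vartheta_\alpha}$. If such an $F$ depends only on the outcomes in $W_j$, then $\Op(F)$ commutes with $N_{W_j}$. The two therefore have a joint distribution.

A function of the $\beta_j$ costs little kinetic energy, but it can move many particles to the same place. A function of the $\zeta_j$ adds at most one particle to each cell, by (\ref{op}), so that Lemma~\ref{har} applies to it. This is the reason for using both.

\subsection{Absence of phase slips}

For cells $\alpha\subset I_j'$ and $\alpha'\subset I_{j+1}'$ let $T_{\alpha\alpha'}=U_\alpha^*U_{\alpha'}$. We write $T^\#$ for either $T$ or $T^*$, and $|T|^2=T^*T$.

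\begin{prop}\label{slip}
Given $\eps$, let $\ell$ be small enough and $\nu$ large enough, and let $W_j$ lie in the bulk.

{\rm (a)} With probability at least $1-e^{-c_*M}$, the number $k=N_{W_j}$ lies in $[4\sigma M\ell,4M\ell/\sigma]$, and the four numbers
\begin{equation}\label{four}
\zeta_j,\quad\zeta_{j+1},\quad\frac{2\beta_j}{\kappa\sqrt k},\quad\frac{2\beta_{j+1}}{\kappa\sqrt k}
\end{equation}
are within $\eps$ of a common point of the unit circle.

{\rm (b)} For every bijection $\alpha\mapsto\alpha'$ between the cells of $I_j'$ and those of $I'_{j+1}$, the operator $\mathcal R=n^{-1}\sum_\alpha|T^\#_{\alpha\alpha'}-1|^2$ satisfies $\la1(\mathcal R>\eps)\ra\le e^{-c_*M}$.
\end{prop}

\begin{proof}
Write $W=W_j$. By Proposition~\ref{loc} we may replace $\Psi$ by its projection onto (\ref{loceq}). This is a sum of at most $CM^2$ vectors, each with a definite number $k_0$ of particles in the state $u_W$ and a definite value $k_+\le CM\ell^2$ of $n_W^+$. For small $\ell$ we have $2\sigma M\ell\le k_0\le4M\ell/\sigma$.

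We pass to coherent states, as in \cite{RS}. Let $\Xi$ be one of these vectors with the mode $u_W$ emptied, and let $\mathcal W$ be the Weyl operator of $\sqrt{k_0}\,u_W$. The original vector is the projection of $\mathcal W\Xi$ onto $N_W=k_0+k_+$, multiplied by $(e^{k_0}k_0!/k_0^{k_0})^{1/2}\le CM^{1/4}$. The operators of the events in (a) and (b) commute with $N_W$. It therefore suffices to prove exponential bounds in the state $\mathcal W\Xi$, with $k=k_0+k_+$ fixed in (\ref{four}).

Let $\tilde N_\alpha=\mathcal WN_\alpha\mathcal W^*$, $\psi=\psi(u_\alpha)$ and $\nu_\alpha=k_0\int_\alpha u_W^2$. The range in (\ref{U}) was chosen so as to contain $[\nu_\alpha/2,2\nu_\alpha]$. Schwarz' inequality gives $\psi+\psi^*\le2\sqrt{N_\alpha+1}$, and hence
$$
\tilde N_\alpha=N_\alpha+\nu_\alpha-\sqrt{\nu_\alpha}\,(\psi+\psi^*)\ge\big(\sqrt{N_\alpha+1}-\sqrt{\nu_\alpha}\big)^2-1 .
$$
Also $|\psi-\sqrt{\nu_\alpha}|^2\le\tilde N_\alpha$. We write
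$$U_\alpha-1=(\psi/\sqrt{\nu_\alpha}-1)+\psi\,\big(\ff(N_\alpha)-\nu_\alpha^{-1/2}\big)$$
and note that $l\,(\ff(l)-\nu_\alpha^{-1/2})^2\le C(\sqrt l-\sqrt{\nu_\alpha})^2/\nu_\alpha$ for all $l\geq0$. This shows that $|U_\alpha-1|^2\le C(\tilde N_\alpha+1)/\nu$.

Put $\eta=\eps/40$ and $Y_\alpha=\eta+C(\tilde N_\alpha+1)/\eta\nu$. Then ${\rm Re}\,\omega(U_\alpha-1)\le Y_\alpha$ for $|\omega|=1$. Since $U_\alpha$ is a contraction, $|U_\alpha^\#-1|^2\le2(1-{\rm Re}\,U_\alpha)\le2Y_\alpha$, and so
$$|T^\#_{\alpha\alpha'}-1|^2\le4(Y_\alpha+Y_{\alpha'}).$$
The $Y_\alpha$ act on different tensor factors. On $\mathcal W\Xi$, their average over the cells of $I_j'$ or of $I'_{j+1}$ is at most
$$\eta+\frac{C(k_++n)}{\eta\nu n}\le\eta+\frac C\eta\Big(\ell+\frac1\nu\Big)\le2\eta,$$
if $\ell$ and $1/\nu$ are small.

For $0\le s\le1$ we have
$$\Op\big(\exp(s\,{\rm Re}\,\omega(2e^{i\vartheta_\alpha}-1))\big)\le1+sY_\alpha+Cs^2\le\exp(sY_\alpha+Cs^2).$$
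Take the tensor product of these inequalities, with $s=c\eta$ and $\omega=\pm1,\pm i$. It follows that $|\zeta_j-1|\le\eps$ except with probability $4e^{-c\eta^2n}$, and likewise for $\zeta_{j+1}$. In the same way, $e^{y/4}\le1+y/2$ on $[0,4]$ gives $e^{n\mathcal R/4}\le\exp(2\sum Y_\alpha)$, which is at most $e^{8\eta n}$ on $\mathcal W\Xi$. This proves (b).

Finally, $\la u_j,u_W\ra=\kappa/2$. For a single mode with number operator $\hat n$, the Husimi expectation of $e^{|\beta|^2/2}$ is that of $2^{\hat n+1}$. Thus $\exp(\frac12|\beta_j-\kappa\sqrt{k_0}/2|^2)$ has expectation at most $2^{k_++1}$ in the state $\mathcal W\Xi$. Consequently $|\beta_j-\kappa\sqrt{k_0}/2|^2\le CM\ell^2$, except with probability $e^{-c_*M}$. As $k_0\ge2\sigma M\ell$ and $k_0/k\ge1-C\ell$, this proves (a) for small $\ell$.
\end{proof}

From here to the end of Section 4 we fix one of the intervals $K$ of Theorem~\ref{T2}. We number by $j=1,\dots,J$ those $\hat I_j\subset K$ for which $W_j$ lies in the bulk. A quantity is {\it negligible} if it is smaller than every negative power of $M\Lambda$, uniformly in $K$. Let
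\begin{equation}
m_0=\big\lceil(M\ln(M\Lambda))^{1/2}\big\rceil .
\end{equation}
By the hypothesis of Theorem~\ref{T2}, $m_0=o(M)$, and both $2^{-m_0}$ and $C_*^{m_0}e^{-c_*M}$ are negligible.

Let $\G$ be the event that for every $j\le J$ the conclusion of Proposition~\ref{slip}(a) about (\ref{four}) holds, with some $k$ in the stated range. Then $\Prob(\G^c)\le Je^{-c_*M}$. With arguments taken in $(-\pi,\pi]$, put
$$s_j'=\arg(\zeta_{j+1}\bar\zeta_j),\qquad d_j=\arg(\zeta_j\bar\beta_j).$$
Let $s_j$ be a smooth, compactly supported, gauge invariant real function of $\beta_j/\sqrt M$ and $\beta_{j+1}/\sqrt M$ that equals $\arg(\beta_{j+1}\bar\beta_j)$ in a neighborhood of $\G$. We can take it with all derivatives bounded by constants $C_*$. On $\G$ all these angles are at most $3\eps$ in modulus, so that $s_j'-s_j=d_{j+1}-d_j$ holds there as an identity of real numbers. The continued phase is
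$$\theta_j=\sum_{i<j}s_i .$$

For $f\in\R^J$ with $\sum f_j=0$ and $\sum f_j^2=1$, let $w_j=\sum_{i>j}f_i$ and define
\begin{equation}\label{Th}
\Theta(f)=\sum_{j<J}w_js_j=\sum_jf_j\theta_j,\qquad\Theta'(f)=\sum_{j<J}w_js_j' .
\end{equation}
On $\G$ we have
\begin{equation}\label{diff}
\Theta'(f)-\Theta(f)=\sum_jf_jd_j .
\end{equation}

\section{Bounds on the phase fluctuations}

\subsection{High energies}

\begin{prop}\label{high}
The function $\Theta=\Theta(f)$ satisfies
$$
\big\la\Op(\Theta)\Psi,(H-E_N)\Op(\Theta)\Psi\big\ra\le\frac{C_*}M,\qquad \E\,\Theta^2\le\|\Op(\Theta)\Psi\|^2+\frac{C_*}M .
$$
\end{prop}

\begin{proof}
We regard $\Theta$ as a bounded self-adjoint function of the operators $\beta_j$. With $\partial_j=\partial/\partial\beta_j$ and $\bar\partial_j=\partial/\partial\bar\beta_j$, every smooth function $F$ of the $\beta_j$ obeys
$$[\psi_x,F]=F_x:=\sum_ju_j(x)\bar\partial_jF,\qquad[\cc_j,F]=\partial_jF .$$
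Near $\G$ we have $\bar\partial_j\Theta=(w_{j-1}-w_j)\,i/2\bar\beta_j=f_j\,i/2\bar\beta_j$. We can therefore write
\begin{equation}\label{dec}
\bar\partial_j\Theta=f_jg_j+G_j .
\end{equation}
Here $g_j$ is a smooth cutoff version of $i/2\bar\beta_j$, with $|g_j|\le C_*M^{-1/2}$ and $|\bar\partial_jg_j|\le C_*/M$. The function $G_j$ depends on $\beta_{j-1},\beta_j,\beta_{j+1}$. It and its derivatives are bounded by $C_*J$ and vanish on $\G$. Hence
\begin{equation}\label{grad}
\sum_j\|\bar\partial_j\Theta\,\tP\|^2\le C_*/M .
\end{equation}
The component of $\Theta\tP$ orthogonal to $\Omega$ has squared norm at most $\sum_j\|\cc_j\Theta\tP\|^2$. As $\Theta$ is real, this is the left side of (\ref{grad}), and the second assertion follows.

Since $\Theta$ is gauge invariant, it conserves the difference between the numbers of physical and auxiliary particles. So $\Theta\tP$ has at least $N$ physical particles, and on such states $H\ge E_N$ by Lemma~\ref{en}(i) and the monotonicity of $E_k$ (which holds for all $k$, as $h$, $V$, $v\ge0$). The first quantity in the proposition is thus at most
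$$\la\Theta\tP,(H-E_N)\Theta\tP\ra=\la\Theta\tP,H\Theta\tP\ra-{\rm Re}\,\la\Theta^2\tP,H\tP\ra .$$
A term $\mathsf A^*\mathsf A$ in $H$ contributes
$$\|[\mathsf A,\Theta]\tP\|^2-{\rm Re}\,\big\la[[\mathsf A,\Theta],\Theta]\tP,\mathsf A\tP\big\ra$$
to the right side. For the one-body part the double commutator vanishes. The $u_j$ have disjoint supports, so this part gives $\sum_j\la u_j,(h+V)u_j\ra\|\bar\partial_j\Theta\,\tP\|^2\le C_*/M$.

For the interaction we take $\mathsf A=\psi_x\psi_y$ and obtain
\begin{equation}\label{int}
\frac12\iint v_a(x-y)\Big[\big\|(\Theta_x\psi_y+\Theta_y\psi_x+\Theta_{xy})\tP\big\|^2-2\,{\rm Re}\,\la\Theta_x\Theta_y\tP,\psi_x\psi_y\tP\ra\Big]dx\,dy .
\end{equation}
The supports of different $u_j$ do not interact, and $\|v_a\|_1\|u_j\|_\infty^2\le C_*/M$. By Schwarz' inequality, (\ref{int}) is at most
$$
C_*\sum_j\Big[\frac1M\int_{I_j^+}\|\bar\partial_j\Theta\,\psi_y\tP\|^2dy+\frac1M\|\bar\partial_j^2\Theta\,\tP\|^2+\Big(\frac{\la H_{I_j}\ra}M\Big)^{1/2}\big\||\bar\partial_j\Theta|^2\tP\big\|\Big].
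$$
Insert (\ref{dec}). Since $\la N_{I_j^+}\ra$ and $\la H_{I_j}\ra$ are at most $CM$, the terms with $g_j$ give $C_*\sum_jf_j^2/M$.

The terms with $G_j$ are negligible. This needs an argument only for $\int_{I_j^+}\|G_j\psi_y\tP\|^2dy$. There we write $G_j\psi_y=\psi_yG_j-(G_j)_y$. The function $G_j$ transforms under rotations as $\beta_j$ does, and therefore
$$
\int_{I_j^+}\|\psi_yG_j\tP\|^2dy=\big\la G_j\tP,G_j(N_{I_j^+}-1)\tP\big\ra+\sum_{|i-j|\le1}\|\partial_iG_j\,\tP\|^2 .
$$
This is negligible because $\la N_{I_j^+}^2\ra\le CM^2$.
\end{proof}

\subsection{Low energies}

\begin{prop}\label{low}
If $\eps$ is small enough, depending only on $v$ and $\delta$, then for all $\omega>0$
$$
\big\|1(H-E_N\le\omega)\,\Op(\Theta'(f))\Psi\big\|^2\le\frac{C_*\,\omega}M\sum_jw_j^2+\negl
$$
\end{prop}

We first expand $\Op(s_j')$ according to the number of particles that it moves. Fix $j$. Let $\Av$ be the average over $m$ distinct cells $\alpha_l\subset I_j'$ and $m$ distinct cells $\alpha_l'\subset I'_{j+1}$. Put $T_l=T_{\alpha_l\alpha_l'}$ and
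$$\mathcal T_m=\Av\prod_{l=1}^m(T_l-1).$$
The following lemma is proved in the Appendix.

\begin{lem}\label{ser}
There are real numbers $\lambda_m$, with $|\lambda_m|\le8^m$, such that the vector $\Op(s'_j)\Psi-\frac1{2i}\sum_{m=1}^{m_0}\lambda_m(\mathcal T_m-\mathcal T_m^*)\Psi$ has negligible norm.
\end{lem}

\begin{proof}[Proof of Proposition~\ref{low}]
Let $F$ be real, symmetric, smooth and of compact support. Then
$$\la F\Psi,(H-E_N)F\Psi\ra=N\int\Psi^2|\nabla_1F|^2 .$$
Let $\mathcal D_j$ be the part of this integral with $x_1\in W_j$. We shall show that for $1\le m\le m_0$
\begin{equation}\label{goal}
|\la F\Psi,(\mathcal T_m-\mathcal T_m^*)\Psi\ra|\le C^m\eps^{(m-1)/8}\,(\mathcal D_j/M)^{1/2},
\end{equation}
where $C$ does not depend on $\eps$, $\ell$ or $\nu$. For small $\eps$ these bounds can be summed against $8^m$. Each point lies in at most two of the $W_j$, so Lemma~\ref{ser} and Schwarz' inequality then give
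$$
|\la\Phi,\Op(\Theta')\Psi\ra|\le C_*\Big(\frac1M\sum_jw_j^2\Big)^{1/2}\la\Phi,(H-E_N)\Phi\ra^{1/2}+\negl\cdot\|\Phi\|
$$
for $\Phi=F\Psi$. The complex span of such vectors is a form core, and the proposition follows.

Since $\Psi$, $F$ and the kernel of $\mathcal T_m$ are real, the left side of (\ref{goal}) is the modulus of
$$
\la\Psi,[F,\mathcal T_m]\Psi\ra=\sum_{l=1}^m\Av\,\la\Phi_1,[F,T_l]\Phi_2\ra,
$$
where
$$
\Phi_1=\prod_{k<l}(T_k^*-1)\Psi,\qquad\Phi_2=\prod_{k>l}(T_k-1)\Psi .
$$
Fix $l$ and write $\alpha=\alpha_l$, $\alpha'=\alpha_l'$. With $X$ the positions of $N-1$ particles, $\la\Phi_1,[F,T_l]\Phi_2\ra$ equals
$$
N\int u_\alpha(x)u_{\alpha'}(y)\,\ff(N_\alpha(X)+1)\,\ff(N_{\alpha'}(X)+1)\,\Phi_1(x,X)\Phi_2(y,X)\,\big[F(x,X)-F(y,X)\big].
$$
Let $x_t=(1-t)x+ty$ for $0\le t\le1$, and define the measure
$$
d\mathfrak m=\frac N{\nu|\alpha|}\,1_\alpha(x)\,1_{\alpha'}(y)\,1\big(N_\alpha(X),N_{\alpha'}(X)\le\nu/\sigma\big)\,dx\,dy\,dX\,dt .
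$$
Below, $\Phi_1$ is evaluated at $(x,X)$ and $\Phi_2$ at $(y,X)$, and the index $t$ denotes evaluation at $(x_t,X)$. By symmetry, $\int\Phi_i^2\,d\mathfrak m\le C\|\Phi_i\|^2$. Since $|x-y|\le C\ell$,
\begin{equation}\label{cs}
\Av\,|\la\Phi_1,[F,T_l]\Phi_2\ra|\le C\ell\,\Big(\Av\int\Psi_t^2|\nabla_1F|_t^2\,d\mathfrak m\Big)^{1/2}\Big(\Av\int\frac{\Phi_1^2\Phi_2^2}{\Psi_t^2}\,d\mathfrak m\Big)^{1/2}.
\end{equation}
In the first factor, the average over the $n^2$ pairs $(\alpha,\alpha')$ spreads $x$ and $y$ over $D\times I_j'$ and $D\times I_{j+1}'$. Replace $y$ by $x_t$ as a variable if $t\ge\frac12$, and $x$ by $x_t$ otherwise. The Jacobian is at most $8$, and we get
\begin{equation}\label{first}
\Av\int\Psi_t^2|\nabla_1F|_t^2\,d\mathfrak m\le\frac{8r^2\ell}{\nu|\alpha|n^2}\,\mathcal D_j=\frac8{\nu n}\,\mathcal D_j\le\frac{C}{M\ell}\,\mathcal D_j .
\end{equation}

For the second factor we combine a crude bound with a bound that is small. The crude one is
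\begin{equation}\label{crude}
\int\Phi_i^6\,\Psi_t^{-4}\,d\mathfrak m\le C^m,\qquad i=1,2,
\end{equation}
for every choice of the cells. Consider $i=1$; the other case is symmetric. The kernels of the $T_k^*$ are nonnegative, so $|\Phi_1|$ is at most the sum of $\prod_{k\in\mathcal S}T_k^*\Psi$ over all $\mathcal S\subset\{1,\dots,l-1\}$. For symmetric $\varphi\ge0$,
$$
(T_k^*\varphi)(Y)\le\frac C{\nu|\alpha|}\,1\big(N_{\alpha_k'}(Y)\le\nu/\sigma\big)\sum_{i:\,y_i\in\alpha_k'}\int_{\alpha_k}\varphi(y_1,\dots,y_{i-1},x',y_{i+1},\dots)\,dx' .
$$
The kernel on the right has mass at most $C$. By H\"older's inequality we may thus move the sixth power onto $\Psi$, at the cost of a factor $C^m$.

The resulting integral involves two configurations. In the argument of $\Psi^6$ there are $m'=|\mathcal S|+1$ marked particles, one in $\alpha$ and one in each $\alpha_k$, $k\in\mathcal S$. In the argument of $\Psi^{-4}$ these have been moved to $x_t$ and to uniformly distributed points of the cells $\alpha_k'$. The new positions are sparse. The integral is therefore at most $C^m\nu^{-m'}$ times an average of the left side of (\ref{hareq}), with $p=4$ and with $f$ the indicator function of a product of $m'$ cells. Lemma~\ref{har} bounds it by $C^m(M|\alpha|/\nu r^2)^{m'}\le C^m$. This proves (\ref{crude}).

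The small bound comes from Proposition~\ref{slip}(b). A random choice of $k\le m_0$ disjoint pairs of cells can be made by choosing a random bijection and then $k$ of its pairs. The operators of disjoint pairs commute, and $k\le n/2$. Hence
\begin{equation}\label{small}
\Av\Big\|\prod_{i=1}^k(T_i^\#-1)\Psi\Big\|^2\le\max_{\rm bijections}\la(2\mathcal R)^k\ra\le(2\eps)^k+8^ke^{-c_*M}\le2(2\eps)^k .
\end{equation}
By (\ref{crude}) and H\"older's inequality,
$$
\int\frac{\Phi_1^2\Phi_2^2}{\Psi_t^2}\,d\mathfrak m\le\Big(\int\Phi_1^2\,d\mathfrak m\Big)^{\frac12}\Big(\int\frac{\Phi_1^6}{\Psi_t^4}\,d\mathfrak m\Big)^{\frac16}\Big(\int\frac{\Phi_2^6}{\Psi_t^4}\,d\mathfrak m\Big)^{\frac13}\le C^m\|\Phi_1\| ,
$$
and the same holds with $\|\Phi_2\|$. One of $\Phi_1,\Phi_2$ has at least $(m-1)/2$ factors. By (\ref{small}), the average of the last integral is thus at most $C^m\eps^{(m-1)/4}$. Together with (\ref{cs}) and (\ref{first}) this gives (\ref{goal}).
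\end{proof}

\section{Proof of Theorems~\ref{T1} and~\ref{T2}}

\subsection{The variance of the phase}

Fix $K$ as before. We use the orthonormal basis
$$f^k_j=\sqrt{2/J}\,\cos\big(\pi k(j-\tfrac12)/J\big),\qquad1\le k\le J-1,$$
of the sequences with sum zero. The corresponding $w^k$ satisfy
$$\sum_j(w^k_j)^2=\big(2\sin(\pi k/2J)\big)^{-2}\le(J/2k)^2 .$$
Split $\Op(\Theta(f^k))\Psi$ at the excitation energy $\omega=k/J$. The part above $\omega$ is bounded by Proposition~\ref{high}. In the part below $\omega$ we replace $\Theta$ by $\Theta'$, using (\ref{diff}), and apply Proposition~\ref{low}. This gives
$$
\E\,\Theta(f^k)^2\le\frac{C_*J}{Mk}+2\,\E\Big[1_\G\Big(\sum_jf^k_jd_j\Big)^2\Big].
$$
The negligible terms have been absorbed in the first term. Now sum over $k$, and use Parseval's identity on both sides and $|d_j|\le3\eps$. With $\bar\theta$ the mean of the $\theta_j$, we obtain
\begin{equation}\label{var}
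\frac1J\sum_{j=1}^J\E\,(\theta_j-\bar\theta)^2\le18\eps^2+C_*\frac{1+\ln J}M=18\eps^2+o(1),
\end{equation}
uniformly in $K$.

\subsection{From the phase to the density matrix}

Let $\bar n_j=\int_{\hat I_j}\rTF$ and $\kappa_1=\la u_j,u_{\hat I_j}\ra=\kappa/\sqrt2$. For each $K$ define
$$
\varphi_K=\frac1{\kappa_1}\sum_{j=1}^J\sqrt{\bar n_j}\,u_j,\qquad\tilde\varphi_K=\sum_{j=1}^J\sqrt{\bar n_j}\,u_{\hat I_j},\qquad\Sigma_K=\frac1{\kappa_1}\sum_{j=1}^J\sqrt{\bar n_j}\,\beta_j .
$$
Write $\|\varphi\|_\gamma=\la\varphi,\gamma\varphi\ra^{1/2}$. Then $\E|\Sigma_K|^2=\|\varphi_K\|_\gamma^2+\|\varphi_K\|^2$. Let $\delta'N$ be the mass of $\rTF$ outside the bulk. It satisfies $\delta'\to0$ as $\delta\to0$.

On $\G$, the numbers $\theta_j$ and $\arg\beta_j-\arg\beta_1$ agree modulo $2\pi$. Therefore, on $\G$,
$$
|\Sigma_K|\ge\frac1{\kappa_1}\sum_j\sqrt{\bar n_j}\,|\beta_j|\Big(1-\frac12(\theta_j-\bar\theta)^2\Big),
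$$
and $\sqrt{\bar n_j}\,|\beta_j|\le CM\ell$ there. By Proposition~\ref{slip}(a), $|\beta_j|\ge(1-\eps)\kappa_1(N_{W_j}/2)^{1/2}$ except with probability $e^{-c_*M}$. By Lemma~\ref{en}(iv), $N_{W_j}\ge2(1-\eps)\bar n_j$ except with a probability whose average over all $K$ and $j$ tends to zero. Together with (\ref{var}) this yields
$$\sum_K\E|\Sigma_K|\ge(1-\delta'-C\eps-o(1))\,N .$$
There are at most $2R$ intervals $K$, so $\sum_K\|\varphi_K\|\le C(NR)^{1/2}=o(N)$. Consequently
\begin{equation}\label{lb}
\sum_K\|\varphi_K\|_\gamma\ge(1-\delta'-C\eps-o(1))\,N .
\end{equation}

It remains to replace $\varphi_K$ by $\sqrt N\,1_K\phi$. The difference $\varphi_K-\tilde\varphi_K$ lies in the range of $\sum_jq_{\hat I_j}$. Proposition~\ref{loc} and Lemma~\ref{num} give $\la n^+_{\hat I_j}\ra\le CM\ell^2$. By Schwarz' inequality,
$$
\sum_K\|\varphi_K-\tilde\varphi_K\|_\gamma\le(CN)^{1/2}\Big(\sum_{K,j}\la n^+_{\hat I_j}\ra\Big)^{1/2}\le C\sqrt\ell\,N\le C\eps N .
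$$
Since $R\to\infty$, we have $\sum_K\|\tilde\varphi_K-\sqrt N\,1_K\phi\|^2\le(\delta'+o(1))N$. These functions have disjoint supports, and hence
$$\sum_K\|\tilde\varphi_K-\sqrt N\,1_K\phi\|_\gamma\le(\sqrt{\delta'}+o(1))\,N .$$
Finally, $\sum_K\|1_K\phi\|_\gamma\le(\sum_K\|\phi_K\|_\gamma^2)^{1/2}$, because $\sum_K\|1_K\phi\|^2=1$. Thus (\ref{lb}) implies
$$
\liminf\Big(\frac1N\sum_K\la\phi_K,\gamma\phi_K\ra\Big)^{1/2}\ge1-2\sqrt{\delta'}-C\eps .
$$
We let $\eps\to0$ and then $\delta\to0$. The opposite inequality holds because the $\phi_K$ are orthonormal. This proves Theorem~\ref{T2}.

Under (\ref{cond}) we may take $\Lambda=2R$, since $2R\le N$. Then $\la\phi,\gamma\phi\ra/N\to1$. As $\gamma/N$ is positive and has trace $1$, this implies convergence in trace norm. Theorem~\ref{T1} is proved. \qed

\appendix
\section{Appendix: Proof of auxiliary Lemmas}

\begin{proof}[Proof of Lemma~\ref{en}]
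(i) The lower bound $0$ holds because $h$, $V$ and $v$ are nonnegative. For the upper bound, multiply the $k$-particle ground state by $\varphi=R^{-1/2}u(z/R)\,b_r$ in a new variable, with $u$ as in Section 3.1. This raises the energy by at most $C+k\|v_a\|_1\|\varphi\|_\infty^2\le C+Ck/MR$.

For the last bound let $\Psi'$ be the ground state of $k+1$ particles. Let $\chi$ be a fixed smooth function of $z/R$, compactly supported in $\{V\ge1-\delta/2\}$ and not identically zero on $\{V<1\}$. Evaluating the energy of $\chi(z_1)\Psi'$ in two ways gives
$$E_{k+1}\|\chi\Psi'\|^2+\|\chi'\Psi'\|^2\ge(E_k+1-\delta/2)\,\|\chi\Psi'\|^2 .$$
Here $\|\chi'\Psi'\|\le C/R$. Moreover $\|\chi\Psi'\|\ge c$ by the convergence of the density, which applies because $k/N\to1$.

(ii) Take smooth functions with $\chi_1^2+\chi_2^2=1$, such that $\chi_1=1$ on $I$ and $\chi_1=0$ outside $I^+$. For a set $\mathcal S$ of labels put $\chi_{\mathcal S}=\prod_{i\in\mathcal S}\chi_1(z_i)\prod_{i\notin\mathcal S}\chi_2(z_i)$. The IMS formula gives $H\ge\sum_{\mathcal S}\chi_{\mathcal S}H\chi_{\mathcal S}-CN_{I^+}$. Drop the interaction between $\mathcal S$ and its complement. The energy of the complement is at least $E_N-C|\mathcal S|$, by (i), and $|\mathcal S|\le N_{I^+}$ on the support of $\chi_{\mathcal S}$. The energy of $\mathcal S$ is at least $H_I$, and $\sum_{\mathcal S}\chi_{\mathcal S}H_I\chi_{\mathcal S}=H_I$.

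(iii) We may assume $0\le\lambda\le\lambda_0$. Divide $I$ into equal intervals of length $d=(1+o(1))M^{-1/3}$, and drop the interactions between them. Fix $\eta>0$ and let $k_1=\lceil5\lambda_0Md\rceil$. For $\eta Md\le k\le k_1$ all error terms in (\ref{neu}) tend to zero, since $k\sim M^{2/3}$, $a=r^2/4M$ and $r\to0$. For these $k$,
$$E^{\rm N}(k,d)\ge\frac{k^2}{2Md}-o(Md)\ge\lambda k-\frac12\lambda^2Md-o(Md).$$
For smaller $k$ we use $E^{\rm N}\ge0\ge\lambda k-\lambda_0\eta Md$. For larger $k$, superadditivity gives $E^{\rm N}(k,d)\ge(k/2k_1)E^{\rm N}(k_1,d)\ge\lambda_0k$. Now sum over the intervals and let $\eta\to0$.

(iv) Let $\lambda_I=\max_I(1-V)$. Since $V\ge1$ outside $[-R,R]$, we have $H-N\ge\sum_I(H_I-\lambda_IN_I)$. As $H_I$ commutes with $N_I$, we may use (iii) with $\lambda=\lambda_I\pm\eta$, where the sign is that of $N_I-\lambda_IM|I|$. This gives
$$H_I-\lambda_IN_I\ge\eta\,\big|N_I-\lambda_IM|I|\big|-\tfrac12(\lambda_I^2+\eta^2)M|I|-o(M).$$
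Comparison with (\ref{tf}) yields $\sum_I\E\big|N_I-\lambda_IM|I|\big|\le C\eta N+o(N)$, for every fixed $\eta>0$. Since $\lambda_IM|I|=\int_I\rTF+o(M)$, the claim follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{num}]
Fix a smooth $\chi$ with $1_{[-1/2,1/2]}\le\chi\le1_{[-1,1]}$, and let $\mathcal N_y=\sum_i\chi(z_i-y)$. The function $y\mapsto\E\,e^{\mathcal N_y}$ is continuous, is at least $1$, and tends to $1$ at infinity. Let $y$ maximize it, and put $\Phi=e^{\mathcal N_y/2}\Psi$ and $k=\la\mathcal N_y\ra_\Phi$. By Jensen's inequality,
$$\E\,e^{\mathcal N_{y'}}\ge\E\,e^{\mathcal N_y}\cdot\exp\la\mathcal N_{y'}-\mathcal N_y\ra_\Phi ,$$
so that $\la\mathcal N_{y'}\ra_\Phi\le k$ for all $y'$. For $I=[y-1,y+1]$ it follows that $\la N_{I^+}\ra_\Phi\le4k$. Moreover
$$\la H-E_N\ra_\Phi=\tfrac14\Big\la\sum_i\chi'(z_i-y)^2\Big\ra_\Phi\le Ck .$$
Parts (ii) and (iii) of Lemma~\ref{en} now give $\lambda k-\lambda^2M-o(M)\le Ck$ for every fixed $\lambda>0$. Taking $\lambda=C+1$ shows that $k\le CM$. Jensen's inequality once more gives $\E\,e^{\mathcal N_y}\le e^k$, which is the first assertion.

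For the second, let $\varphi$ be $b_r$ times a normalized bump of width $A$, supported in $|z-z_0|\le A/2$. Let $0\le\chi\le1_B$ be smooth, equal to $1$ for $|z-z_0|\le2A/3$, and such that $\chi'^2\le C\chi$. Put $\mathcal N=\sum_i\chi(z_i)$. For any normalized $N$-particle state $\Phi$, we use $\Phi\otimes\varphi^{\otimes k}$ as a trial state for $N+k$ particles, with $k=\lfloor c_2M\rfloor\le M$. Lemma~\ref{en}(i) gives
$$
E_N+k(1-\delta)\le\la H\ra_\Phi+k\Big[CA^{-2}+1-3\delta+o(1)+\frac{C(\la\mathcal N\ra_\Phi+k)}{MA}\Big].
$$
For large $A$ and small $c_2$ this implies $\la H-E_N\ra_\Phi\ge cM-C\la\mathcal N\ra_\Phi$. If $\Phi=e^{-t\mathcal N/2}\Psi$ with $0\le t\le1$, the left side is at most $C\la\mathcal N\ra_\Phi$. Hence $-\frac d{dt}\ln\E\,e^{-t\mathcal N}=\la\mathcal N\ra_\Phi\ge2c_1M$ for some $c_1>0$. Thus $\E\,e^{-N_B}\le\E\,e^{-\mathcal N}\le e^{-2c_1M}$, and Markov's inequality applies.
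\end{proof}

\begin{proof}[Proof of Lemma~\ref{dom}]
Let $\varrho(x_1,\dots,x_m)=\frac{N!}{(N-m)!}\int\Psi^2\,dx_{m+1}\cdots dx_N$. In the Feynman-Kac formula, drop all potential terms that involve the particles in $S$. The other particles then evolve with a semigroup of norm $e^{-tE_{N-m}}$, and $E_N-E_{N-m}\le Cm$. This gives
$$
\E\sum_Sf(\omega_S)\le C^m\int\varrho(\omega(-1))^{1/2}\varrho(\omega(3))^{1/2}f\,d\W^m .
$$
The same argument gives $\varrho^{1/2}\le C^mp_1^{\otimes m}\varrho^{1/2}$ pointwise. By Schwarz' inequality and (\ref{pt}),
$$
\varrho(y_1,\dots,y_m)\le C^m\,\E\prod_{l=1}^m\sum_ip_1(y_l,x_i).
$$
Each sum over $i$ is at most $Cr^{-2}\sum_{j\in\mathbb Z}e^{-j^2/8}N_{I(j)}$, where $I(j)$ is the unit interval at distance $j$ from $y_l$. By Lemma~\ref{num}, the $L^m$ norm of $N_{I(j)}$ is at most $C(M+m)$. H\"older's inequality gives $\varrho\le(C(M+m)/r^2)^m$, and (\ref{dom1}) follows.

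For the second statement, expand $\prod_{k\notin S}\big(1+(e^{\int G(\omega_k)}-1)\big)$ and apply (\ref{dom1}) with $m+j$ paths. The bound obtained is $(CM/r^2)^m\int f\,d\W^m$ times
$$
\sum_{j\ge0}\Big(1+\frac jM\Big)^{m+j}\frac{(CC_1m)^j}{j!}.
$$
We have $(1+j/M)^m\le e^j$ and $(1+j/M)^j\le2^j+j!\,(2e/M)^j$. The sum is therefore at most $e^{CC_1m}+\sum_j(CC_1m/M)^j$, which is bounded by $C^m$ if $m/M$ is small.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{ser}]
Let $Z=\zeta_{j+1}\bar\zeta_j$. Then $|Z|\le4$, and $|Z-1|\le3\eps$ on $\G$. The polynomial
$$P={\rm Im}\sum_{k=1}^{m_0}\frac{(-1)^{k+1}}k(Z-1)^k$$
differs from $s_j'$ by at most $2^{-m_0}$ on $\G$, and by at most $C^{m_0}$ elsewhere. So $\Op(s_j'-P)\Psi$ has negligible norm. It suffices to show that for $k\le m_0$
\begin{equation}\label{coef}
\Op\big((Z-1)^k\big)=\sum_{m=0}^k\lambda_{km}\mathcal T_m,\qquad\lambda_{km}\in\R,\qquad\sum_m|\lambda_{km}|\,8^{-m}\le2\cdot4^{-k},
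\end{equation}
with $\mathcal T_0=1$. Indeed, $\mathcal T_0$ does not contribute to the imaginary part, and $\sum_{k\ge1}2\cdot4^{-k}<1$.

The function $(Z-1)^k$ is the average of $\prod_{l=1}^k(4e^{i(\vartheta_{\alpha_l'}-\vartheta_{\alpha_l})}-1)$ over $k$ independent, uniformly chosen pairs of cells. Let $\mathcal S$ be the set of indices whose pair shares a cell with another pair. Under $\Op$, an index outside $\mathcal S$ gives the factor $T_l-1$. Expand the product over $\mathcal S$. By (\ref{op}), a term vanishes if it contains a cell twice, and otherwise it is a product of operators $T_l$, up to a sign. Write each of these as $(T_l-1)+1$.

We get at most $3^{|\mathcal S|}$ terms. Each is, up to a sign, a product of $m\ge k-|\mathcal S|$ factors $T_l-1$ belonging to disjoint pairs. Given the pattern of coincidences, its average is $\mathcal T_m$, by symmetry among the cells. The sum in (\ref{coef}) is thus at most $8^{-k}$ times the average of $24^{|\mathcal S|}$.

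At least $|\mathcal S|/3$ indices repeat a cell of an earlier index, since each such index accounts for itself and for at most two first occurrences. The probability that $|\mathcal S|=i$ is therefore at most $2^k(2k/n)^{i/3}$. As $k\le m_0=o(n)$, the average of $24^{|\mathcal S|}$ is at most $2\cdot2^k$. This proves (\ref{coef}).
\end{proof}

\end{document}
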